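\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Rep}{\mathcal{R}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{theoremintro}{Theorem}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{example}[theorem]{Example}
\newtheorem*{notation}{Notation}

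\title{Isomonodromic Brill--Noether theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the special vector bundles that appear when the monodromy of a connection is fixed and the complex structure varies. For almost every monodromy of any rank on the sphere with $m$ punctures, we show that a splitting type occurs if and only if its expected codimension is at most $m-3$. This determines the strata of the Malgrange divisor. On a closed surface of genus $g\geq 2$, we show that almost every local system of rank $n$ acquires a holomorphic subbundle of rank $r$ and degree $d$ for some complex structure if and only if $nd+r(n-r)(g-1)\leq 3g-3$. For generic monodromy, this extends the existence theorem of Gallo, Kapovich and Marden from rank two to every rank.
\end{abstract}
\maketitle

\section*{Introduction}

A local system is a topological object, but each complex structure on the underlying surface turns it into a holomorphic vector bundle. Let $\rho$ be a representation in $\GL_n(\C)$ of the fundamental group of the sphere with $m\geq 3$ punctures, and choose a logarithm of each local monodromy. Every point $\tau$ of the Teichm\"uller space $\T_{0,m}$ then gives a bundle $E_\tau$ on $\PP^1$ with a logarithmic connection of monodromy $\rho$. This is the isomonodromic family of $\rho$. In degree zero it is governed by the Schlesinger equations wherever $E_\tau$ is trivial, and their solutions have poles along the Malgrange divisor $\Theta$, where it is not \cite{Mal}. In any degree, $\T_{0,m}$ is stratified by the loci
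\[
U^{\vec e}(\rho)=\{\tau\in\T_{0,m}\mid E_\tau\cong\OO(e_0)\oplus\cdots\oplus\OO(e_{n-1})\},
\]
whose expected codimension is $u(\vec e)=\sum_{a,b}\max\{0,e_a-e_b-1\}$. As in Brill--Noether theory, the basic question is which of these loci are nonempty.

Much of the work on bundles in isomonodromic families restricts what can happen. If $\rho$ is irreducible, then consecutive entries of the ordered splitting type differ by at most $m-2$, see \cite{AB}. Heu \cite{Heu} bounded the codimension of the special loci from below in rank two. Semistability of the general member in higher rank was studied by Biswas--Heu--Hurtubise \cite{BHH} and by Landesman--Litt \cite{LL}, who corrected the statements of \cite{BHH}.

The existence problem goes back to Poincar\'e, who inferred from a parameter count that a general monodromy of rank two comes from a second order equation without apparent singularities, provided the singular points may move. In other words, the deepest possible stratum should be nonempty. The analogue for closed surfaces is the theorem of Gallo, Kapovich and Marden \cite{GKM}, and punctured surfaces are treated in \cite{Gup,FG,Nas}. These proofs construct projective structures and are special to rank two. In rank at least three, we know of no earlier result deciding which strata are met by the family of a general representation. Our first theorem answers this on the sphere.

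\begin{theoremintro}[Theorem~\ref{thm:sphere}]\label{intro:A}
Let $n\geq2$ and $m\geq 3$. For almost every $\rho$, every choice of logarithms, and every $\vec e\in\Z^n$ with $|\vec e|=\deg E_\tau$, the locus $U^{\vec e}(\rho)$ is nonempty if and only if
\[
u(\vec e)\leq m-3.
\]
In this case it is smooth of pure dimension $m-3-u(\vec e)$, it is infinite if $m\geq4$, and its closure is the union of the loci $U^{\vec f}(\rho)$ for which $\OO(\vec f)$ is a specialization of $\OO(\vec e)$.
\end{theoremintro}

For example, in rank three the types $(1,0,-1)$, $(2,-1,-1)$ and $(2,0,-2)$ occur exactly when $m\geq4$, $m\geq 7$ and $m\geq 8$, respectively. The bound on consecutive entries allows the last type as soon as $m=4$. It also follows that in rank at least three the divisor $\Theta$ is singular exactly when $m\geq7$, see Corollary~\ref{cor:theta}.

\subsection*{Subbundles on closed surfaces}
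Let $\Sigma_g$ be a closed oriented surface of genus $g\geq2$. A representation $\rho\colon\pi_1(\Sigma_g)\to\GL_n(\C)$ gives a bundle $E_\tau$ of degree zero for each $\tau\in\T_g$, and we measure how special it is by the degrees of its subbundles. By a theorem of Hirschowitz, a general bundle of degree zero has a subbundle of rank $r$ and degree $d$ exactly when $nd+r(n-r)(g-1)\leq0$, see \cite{RT}. We show that each of the $3g-3$ moduli of the curve relaxes this inequality by one.

\begin{theoremintro}[Theorem~\ref{thm:closed}]\label{intro:B}
Let $g\geq2$, $0<r<n$ and $d\in\Z$. For almost every $\rho$, there is a point $\tau\in\T_g$ such that $E_\tau$ has a holomorphic subbundle of rank $r$ and degree $d$ if and only if
\[
nd+r(n-r)(g-1)\leq 3g-3.
\]
\end{theoremintro}

Such a subbundle is the same as a $\rho$-equivariant holomorphic map from the universal cover to a Grassmannian. For $n=2$ and $d=g-1$ this map is the developing map of a projective structure. In that case \cite{GKM} is stronger, since it covers every nonelementary representation in $\mathrm{SL}_2(\C)$. We do not identify the exceptional representations in either theorem. Some must be excluded: a diagonal representation on the sphere has constant splitting type, and a unitary representation of $\pi_1(\Sigma_g)$ gives only semistable bundles.

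\subsection*{Inductive approach}
Teichm\"uller space is not compact, so nonemptiness cannot be read from a cohomology class. We construct the required points near its boundary. When a node is smoothed with parameter $t$, the two sides are glued by the powers $t^\lambda$, where $\lambda$ runs over the exponents of the monodromy around the node. We let $t$ tend to zero along a spiral on which exactly two of these powers keep the same order of magnitude. Their ratio survives in the limit as a free parameter, and we use it to impose one more condition on the bundle. By choosing the spiral we choose which condition is imposed.

On the sphere we record the conditions by ordered vectors and the invariant $u+\inv$, and the induction performs one elementary shift of the vector at each step. This technique is that of Bud--Haburcak \cite{BH} for covers of $\PP^1$, where each step attaches an elliptic curve. It is a one-pointed form of the reduced word description in \cite{LLV,Pfl,Agg}. For $n=2$ and $m=4$, our points are the poles of Painlev\'e~VI transcendents that accumulate at a critical point, which are visible in Jimbo's asymptotics \cite{Jim,Guz}. The plan of assembling an equivariant map from pairs of pants comes from \cite{GKM}.

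\subsection*{Outline}
Section~\ref{sec:flags} introduces flags and orderings of exponents, and constructs the spirals. Section~\ref{sec:dim} shows that the strata on the sphere have the expected dimension, and Section~\ref{sec:regen} shows that they are nonempty. Closed surfaces are treated in Section~\ref{sec:closed}.

\begin{notation}
We write $|\vec e|=\sum_a e_a$. ``Almost every'' refers to Lebesgue measure on the smooth locus of the variety $\Hom(\pi_1,\GL_n(\C))$. For bundles, $\End$ and $\Hom$ denote sheaves.
\end{notation}

\section{Flags, splitting types and exponents}\label{sec:flags}

The induction requires a refinement of the splitting type that remembers a flag at one puncture. We define it first, and then explain how the exponents of a connection produce flags.

\begin{defn}
A \emph{flag} on a bundle $E$ of rank $n$ at a point $p$ is a chain of bundles $(E^j)_{j\in\Z}$, all equal to $E=E^0$ away from $p$, such that $E^{j+1}\subset E^j$ has colength one and $E^{j+n}=E^j(-p)$. A local meromorphic section has \emph{order} $j$ if it lies in $E^j$ but not in $E^{j+1}$. We write $\End(E^\bullet)$ for the sheaf of endomorphisms preserving every $E^j$.
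\end{defn}

This is equivalent to a complete flag in the fiber $E|_p$. For an ordered vector $\vec e\in\Z^n$, give $\OO(\vec e)=\bigoplus_{a=0}^{n-1}\OO(e_a)$ the flag for which a local generator of $\OO(e_a)$ has order $a$. As in \cite{BH}, set
\[
\inv(\vec e)=\#\{a<b\mid e_a<e_b\},\qquad \ell(\vec e)=u(\vec e)+\inv(\vec e).
\]

\begin{lemma}\label{lem:type}
A bundle on $\PP^1$ with a flag at $p$ is isomorphic to $\OO(\vec e)$ for a unique $\vec e\in\Z^n$, called its \emph{type}. Moreover, $h^1(\End(E^\bullet))=\ell(\vec e)$.
\end{lemma}

\begin{proof}
Let $z$ be a coordinate on $\PP^1$ vanishing at $p$. Consider the set of orders of the meromorphic sections that are regular away from $p$. It is bounded above and contains all sufficiently negative integers. Division by $z$ shows that it is stable under subtracting $n$. Hence it equals $\{a+kn\mid 0\leq a<n,\ k\leq e_a\}$ for a unique $\vec e$. Choose such a section $y_a$ of order $a+ne_a$. The sections $z^{-k}y_a$ with $k\geq0$ realize each order once, so the $y_a$ form a frame away from $p$. The sections $z^{-e_a}y_a$ have orders $0,\dots,n-1$, so they form a frame at $p$. This gives the isomorphism. Finally,
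\[
\End(E^\bullet)=\bigoplus_{a\leq b}\OO(e_b-e_a)\oplus\bigoplus_{a<b}\OO(e_a-e_b-1),
\]
and the first cohomology of this bundle has dimension $\ell(\vec e)$.
\end{proof}

\emph{Renumbering} the flag, by replacing $E^j$ with $E^{j+1}$, changes the type to $(e_1,\dots,e_{n-1},e_0-1)$. It does not change $\End(E^\bullet)$ or $\ell$.

\begin{lemma}[{cf.\ \cite[Section 1]{BH}}]\label{lem:shift}
If $\ell(\vec e)>0$, then after renumbering we have $e_0<e_1$. Let $\vec e\,'$ be the vector obtained by exchanging these two entries. Then $\ell(\vec e\,')=\ell(\vec e)-1$, and a flag of type $\vec e\,'$ can be turned into one of type $\vec e$ by changing only the $E^j$ with $j\equiv1\pmod n$.
\end{lemma}

\begin{proof}
If no renumbering has $e_0<e_1$, then $e_0\geq\cdots\geq e_{n-1}\geq e_0-1$, and so $\ell(\vec e)=0$. The exchange preserves $u$ and lowers $\inv$ by one. For the last assertion, exchange the first two summands of $\OO(\vec e\,')$.
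\end{proof}

\begin{example}
The vector $(2,-1,-1)$ has $\ell=4$. It is a renumbering of $(0,2,-1)$, and the exchange gives $(2,0,-1)$. Three more steps give $(2,0,0)$, $(2,1,0)$ and $(2,1,1)$. The last vector has $\ell=0$.
\end{example}

Now consider a flat bundle on a punctured disc with coordinate $z$, whose monodromy has distinct eigenvalues. Its \emph{exponents} are the numbers $\lambda$ for which $z^\lambda v$ is single valued for some nonzero multivalued flat section $v$. They form $n$ cosets $\mu_1+\Z,\dots,\mu_n+\Z$.

\begin{defn}
An \emph{ordering} is an enumeration $(\lambda_a)_{a\in\Z}$ of the exponents with $\lambda_{a+n}=\lambda_a+1$. Its \emph{trace} is $\tr\lambda=\lambda_0+\cdots+\lambda_{n-1}$. Let $s_a=z^{\lambda_a}v_a$ be the corresponding sections, with $v_{a+n}=v_a$. The ordering extends the bundle over the puncture and defines a flag there, with $E^j$ generated by the $s_a$ for $a\geq j$.
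\end{defn}

The extension $E^0$ depends only on the set $\{\lambda_0,\dots,\lambda_{n-1}\}$, that is, on a logarithm of the monodromy. On a compact curve, the residue theorem shows that $\deg E$ is minus the sum of the traces at the punctures.

\begin{defn}
For $\kappa\in\R$, put $\nu_\kappa(\lambda)=\re\lambda+\kappa\im\lambda$. We call the monodromy \emph{skew} if the numbers $\im\mu_a$ are distinct and, for each $\kappa$, at most one pair $a<b$ satisfies $\nu_\kappa(\mu_a-\mu_b)\in\Z$. An ordering is a \emph{wall} if for some $\kappa$ we have
\[
\nu_\kappa(\lambda_0)=\nu_\kappa(\lambda_1)<\nu_\kappa(\lambda_2)<\cdots<\nu_\kappa(\lambda_n).
\]
\end{defn}

Almost every matrix is skew, since the condition fails only on countably many real algebraic hypersurfaces in the $\mu_a$. Given an ordering and $L\in\C$, define
\[
x_a(L)=\exp\bigl((\lambda_a-\lambda_{a-1})L\bigr).
\]
This depends only on $a$ modulo $n$, and $x_1\cdots x_n=e^L$. We write $x(L)=(x_1(L),\dots,x_n(L))$.

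\begin{lemma}\label{lem:wall}
Suppose that the monodromy is skew.
\begin{enumerate}
\item Every element of $\mu_1+\cdots+\mu_n+\Z$ is the trace of a wall.
\item Given a wall and $\xi\in\C^*$, there is a sequence $L_N$ with $\re L_N\to-\infty$ such that
\[
x(L_N+\zeta)\longrightarrow\bigl(\xi e^{(\lambda_1-\lambda_0)\zeta},0,\dots,0\bigr)
\]
locally uniformly in $\zeta\in\C$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\kappa$ outside a closed discrete subset of $\R$, the function $\nu_\kappa$ is injective on the exponents. The orderings on which it increases differ by shifts of the index, and a shift by one changes the trace by one. So exactly one of them has the prescribed trace. When $\kappa$ crosses an exceptional value, skewness implies that this ordering changes by exchanging $\lambda_{a-1}$ and $\lambda_a$ for $a$ in a single residue class modulo $n$. Note that such an exchange preserves the trace.

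Suppose the class of $1$ never occurs. Then the set $\{\lambda_a\mid a\geq1\}$ is independent of $\kappa$. Choose exponents $\lambda$ inside this set and $\lambda'$ outside it, in different cosets. Then $\nu_\kappa(\lambda-\lambda')\geq0$ for all $\kappa$, which is impossible because $\im\lambda\neq\im\lambda'$. So the class of $1$ occurs at some $\kappa$, and the orderings on either side of this value are walls. This proves (1).

For (2), put $\omega=1-i\kappa$, so that $\nu_\kappa(\lambda)=\re(\omega\lambda)$. Then $\omega(\lambda_1-\lambda_0)=i\theta$ with $\theta$ real and nonzero. Choose $L_0$ with $x_1(L_0)=\xi$, and take $L_N=L_0-2\pi N\omega/|\theta|$.
\end{proof}

Both existence proofs take place in the following setting.

\begin{setup}[Plumbing]\label{setup:plumb}
Cut a surface carrying a local system along a simple closed curve, whose monodromy has distinct eigenvalues. Regard the two new ends as punctures of a Riemann surface. We call them the \emph{tail} and the \emph{head}, with local coordinates $z$ and $w$. An ordering $\lambda$ at the tail gives sections
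\[
s_a=z^{\lambda_a}v_a\ \text{ at the tail},\qquad s'_a=w^{-\lambda_a}v_a\ \text{ at the head}.
\]
Thus $s_{a+n}=zs_a$ and $s'_{a+n}=w^{-1}s'_a$. For $\re L\ll0$, glue the two ends and their flat sections by the relation $\log z+\log w=L$. The result is a marked complex structure on the original surface, carrying the original local system. Changing $L$ by $2\pi i$ changes the marking by a Dehn twist. On the neck we have $zw=e^L$ and
\begin{equation}\label{eq:neck}
s_a=e^{\lambda_aL}s'_a.
\end{equation}
\end{setup}

\section{Dimension results}\label{sec:dim}

In this section we show that the strata on the sphere are smooth of the expected dimension or empty. We first let the monodromy vary, and then apply Sard's theorem.

Let $D=p_1+\cdots+p_m$ be the divisor of punctures and put $p=p_m$. Let $\Rep$ be the manifold of representations whose local monodromies have distinct eigenvalues, together with an ordering at each puncture. It is a countable covering of a Zariski open subset of $\GL_n(\C)^{m-1}$. Over $\Rep\times\T_{0,m}$ we have a holomorphic family of bundles $E^\bullet_\tau$ with a flag at $p$.

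We call a family \emph{versal} at a point if its Kodaira--Spencer map to $H^1(\End(E^\bullet))$ is surjective there. Near such a point, the locus where the type is unchanged is a submanifold of codimension $\ell(\vec e)$, whose tangent space is the kernel of this map.

\begin{lemma}\label{lem:KS}
For fixed $\tau$, the image of the Kodaira--Spencer map of the family over $\Rep$ contains the kernel of
\[
\nabla\colon H^1(\End(E^\bullet))\longrightarrow H^1\bigl(\End(E^\bullet)\otimes K_{\PP^1}(D)\bigr).
\]
\end{lemma}

\begin{proof}
The image of a class under this map is the obstruction to extending $\nabla$ to the corresponding first order deformation, as a logarithmic connection preserving the flag. If $\nabla$ extends, then it is still diagonalizable near each puncture, because the eigenvalues of its residue are distinct modulo $\Z$. The deformed bundle and flag are therefore the ones attached to the deformed monodromy and orderings.
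\end{proof}

\begin{prop}\label{prop:versal}
For almost every $\rho$ and all orderings, the family $E^\bullet_\tau$ is versal at every point of $\T_{0,m}$. In particular, the locus of type $\vec e$ is empty or smooth of pure codimension $\ell(\vec e)$, and it is empty if $\ell(\vec e)>m-3$.
\end{prop}

\begin{proof}
Let $\mathcal U\subset\Rep\times\T_{0,m}$ be the locally closed analytic set where the type is $\vec e$, and write $\End(E^\bullet)=\bigoplus\OO(k_j)$. Recall that $K_{\PP^1}(D)=\OO(m-2)$. There are two cases.

\underline{Case 1:} Some $k_j$ is at most $-m$. The kernel in Lemma~\ref{lem:KS} then has dimension at least
\[
\sum_j\bigl(h^1(\OO(k_j))-h^1(\OO(k_j+m-2))\bigr)\geq m-2.
\]
The Kodaira--Spencer map vanishes along any submanifold on which the type is constant. Hence $\mathcal U$ has codimension at least $m-2>\dim\T_{0,m}$, and its image in $\Rep$ has measure zero.

\underline{Case 2:} All $k_j$ are at least $1-m$. The target of the map in Lemma~\ref{lem:KS} is then zero, so the total family is versal along $\mathcal U$. By Sard's theorem, almost every point of $\Rep$ is a regular value of $\mathcal U\to\Rep$. The copy of $\T_{0,m}$ over such a point is transverse to $\mathcal U$, which means that the restricted family is versal along $\mathcal U$.

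There are countably many types, and the covering map from $\Rep$ sends null sets to null sets. The proposition follows.
\end{proof}

Taking $m=3$ gives the following.

\begin{cor}\label{cor:pants}
For almost every local system on $\PP^1\setminus\{0,1,\infty\}$ and all orderings, the bundle $E$ is balanced. In particular, it is $\OO^{\oplus n}$ if it has degree $0$, and $\OO(-1)^{\oplus n}$ if it has degree $-n$.
\end{cor}

\section{Regeneration on the sphere}\label{sec:regen}

We now prove existence by induction on $m$. We let two punctures collide along a spiral given by Lemma~\ref{lem:wall}. The limit is a bundle from the family with $m-1$ punctures, in which one step of the flag has become free to move.

\begin{setup}\label{setup:sphere}
Let $m\geq4$, and fix $\rho$ and an ordering at each puncture. Cut the sphere along a curve enclosing $p_{m-1}$ and $p$. We obtain a sphere $X$ with punctures $p_1,\dots,p_{m-2}$ and the tail, and a sphere $Y$ whose punctures are the head, $p_{m-1}$ and $p$. We assume that the monodromy along the curve is skew, and that the restrictions $\rho_X$ and $\rho_Y$ satisfy Proposition~\ref{prop:versal} and Corollary~\ref{cor:pants}. The fundamental groups of $X$ and $Y$ are free factors of that of the punctured sphere. So preimages of null sets under restriction are null, and our assumptions hold for almost every $\rho$.

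Choose the coordinate $w$ on $Y$ so that the head, $p_{m-1}$ and $p$ are $0$, $1$ and $\infty$. Locally on $\T_{0,m-1}$, choose a global coordinate $z$ on $X$ that vanishes at the tail and satisfies $|z|>2$ at the other punctures. The plumbed surface is then the $z$-sphere, with $p_{m-1}$ at $z=e^L$ and $p$ at $z=0$.
\end{setup}

Given an ordering $\lambda$ at the tail, let $E_Y^{j,k}$ be the extension of $\rho_Y$ that is prescribed at $p_{m-1}$, equals $E^j$ at $p$, and is generated by the $s'_a$ with $a<k$ at the head. Its degree is $\tr\lambda+k-j$ plus a constant independent of $\lambda$, $j$ and $k$. By Lemma~\ref{lem:wall}(1), we can and do choose $\lambda$ to be a wall such that $\deg E_Y^{j,j}=-n$.

\begin{lemma}\label{lem:frame}
Away from the head, the bundle $E_Y^{0,0}$ has a frame $y_0,\dots,y_{n-1}$ such that $y_j$ has order $j$ at $p$ and
\[
y_j=s'_j+\sum_{a<j}\eta_{aj}s'_a\qquad\text{for }0<|w|<1,
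\]
with constants $\eta_{aj}$. Moreover, $\eta_{01}\neq0$.
\end{lemma}

\begin{proof}
By Corollary~\ref{cor:pants}, the bundle $E_Y^{j,j}$ is $\OO(-1)^{\oplus n}$ and has no cohomology. So $E_Y^{j,j+1}$ has a unique section $y_j$ in which the coefficient of $s'_j$ is $1$. It has order exactly $j$ at $p$, because $E_Y^{j+1,j+1}$ has no sections. The sections $y_0,\dots,y_{n-1}$ are linearly independent, so they form a frame of $E_Y^{0,n}\cong\OO^{\oplus n}$.

Suppose that $\eta_{01}=0$. Modify $E_Y^{1,1}$ at the head so that it is generated by $s'_1$ and the $s'_a$ with $a<0$. The new bundle again comes from an ordering and has degree $-n$, and $y_1$ is a section of it. This contradicts Corollary~\ref{cor:pants}.
\end{proof}

Let $E^\bullet_{X,\tau}$, for $\tau\in\T_{0,m-1}$, be the family attached to $\rho_X$, with the flag defined by $\lambda$ at the tail. By \eqref{eq:neck}, the rescaled frame $\tilde y_j=e^{\lambda_jL}y_j$ satisfies
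\begin{equation}\label{eq:transition}
\tilde y_j=s_j+\sum_{a<j}\eta_{aj}\,x_{a+1}x_{a+2}\cdots x_j\,s_a,\qquad 0\leq j<n,
\end{equation}
with $x=x(L)$. The bundle on the plumbed surface is therefore obtained by gluing $E_{X,\tau}$ over $|z|\geq1$ to the trivial bundle with frame $\tilde y_j$ over $|z|\leq1$, by means of \eqref{eq:transition}. Its flag at $p$ is the one for which $\tilde y_j$ has order $j$.

We now treat $x_1,\dots,x_n$ as independent variables. In the frame $s_0,\dots,s_{n-1}$, each entry of \eqref{eq:transition} is a monomial in $x$ and $z^{-1}$, times a power series in $x_1\cdots x_n/z$ that converges on the unit disc. At $x=(\xi,0,\dots,0)$ the formula reduces to
\begin{equation}\label{eq:limit}
\tilde y_1=s_1+\eta_{01}\xi s_0,\qquad \tilde y_j=s_j\quad(j\neq1).
\end{equation}
Hence \eqref{eq:transition} defines a holomorphic family of flagged bundles $\mathcal E^\bullet_{\tau,x}$ for $x$ near any point $(\xi,0,\dots,0)$. At that point it is $E^\bullet_{X,\tau}$, with the steps $j\equiv1\pmod n$ of the flag moved according to \eqref{eq:limit}. In particular, $E_{X,\tau}$ has the same degree as the bundles in the family of $\rho$.

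\begin{prop}[Regeneration]\label{prop:regen}
Let $e_0<e_1$, and let $\vec e\,'$ be as in Lemma~\ref{lem:shift}. If the type $\vec e\,'$ occurs in the family $E^\bullet_{X,\tau}$, then the type $\vec e$ occurs at infinitely many points of $\T_{0,m}$.
\end{prop}

\begin{proof}
We first find the type $\vec e$ in the limit family.

\begin{claim}
There are $\tau_0\in\T_{0,m-1}$ and $\xi_0\in\C^*$ such that $\mathcal E^\bullet_{\tau_0,(\xi_0,0,\dots,0)}$ has type $\vec e$.
\end{claim}

\begin{proof}\renewcommand{\qedsymbol}{$\lozenge$}
Since $\eta_{01}\neq0$, the parameter $\xi\in\C\cup\{\infty\}$ in \eqref{eq:limit} runs through all choices of the step between $E_X^2$ and $E_X^0$. The value $\xi=\infty$ gives the flag of another ordering, namely the one with $\lambda_0$ and $\lambda_1$ exchanged. We apply Proposition~\ref{prop:versal} to both orderings. The locus where $\xi=0$ gives the type $\vec e\,'$ is nonempty of codimension $\ell(\vec e)-1$. The locus where $\xi=\infty$ gives the type $\vec e$ is empty or has codimension $\ell(\vec e)$. Choose $\tau_0$ in the first locus but not in the second. By Lemma~\ref{lem:shift}, some value $\xi_0$ gives the type $\vec e$ over $\tau_0$, and this value is neither $0$ nor $\infty$.
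\end{proof}

\begin{claim}
The restriction of $\mathcal E^\bullet$ to the slice $S=\{x_2=\cdots=x_n=0\}$ is versal at $(\tau_0,\xi_0)$.
\end{claim}

\begin{proof}\renewcommand{\qedsymbol}{$\lozenge$}
Let $\mathcal A$ be the sheaf of endomorphisms preserving the steps $j\not\equiv1\pmod n$, which do not depend on $\xi$. For every $\xi$, the subsheaf $\End(\mathcal E^\bullet)\subset\mathcal A$ has colength one. This gives an exact sequence
\[
\C\longrightarrow H^1(\End(\mathcal E^\bullet))\longrightarrow H^1(\mathcal A)\longrightarrow0,
\]
and the Kodaira--Spencer class of $\partial/\partial\xi$ spans the image of the first map. The family $E^\bullet_{X,\tau}$ is versal, so the sequence at $\xi=0$ shows that the $\tau$-directions surject onto $H^1(\mathcal A)$. The sequence at $\xi=\xi_0$ now gives the claim.
\end{proof}

Near the point $(\tau_0,(\xi_0,0,\dots,0))$, the locus $Z$ where $\mathcal E^\bullet$ has type $\vec e$ is thus a submanifold transverse to $S$. Take $L_N$ as in Lemma~\ref{lem:wall}(2), with $\xi=\xi_0$. Near $(\tau_0,0)$, the holomorphic maps
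\[
(\tau,\zeta)\longmapsto\bigl(\tau,x(L_N+\zeta)\bigr)
\]
converge uniformly to a local parametrization of $S$. By transversality, their images meet $Z$ for all large $N$. Each intersection point is a plumbed surface on which the flagged bundle of $\rho$ has type $\vec e$. Since $p_{m-1}$ tends to $p$ as $N\to\infty$, infinitely many of these surfaces are distinct.
\end{proof}

\begin{theorem}\label{thm:sphere}
For almost every $\rho$, all orderings, and every $\vec e\in\Z^n$ with $|\vec e|=\deg E_\tau$, the type $\vec e$ occurs in the family $E^\bullet_\tau$ if and only if $\ell(\vec e)\leq m-3$. Consequently, Theorem~\ref{intro:A} holds.
\end{theorem}

\begin{proof}
The inequality is necessary by Proposition~\ref{prop:versal}. There is a unique vector of given sum with $\ell(\vec e)=0$, and it occurs because the countably many other types have positive codimension. This settles the case $m=3$.

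Let $m\geq4$ and $0<\ell(\vec e)\leq m-3$. For almost every $\rho$ we are in Setup~\ref{setup:sphere}, and by induction $\rho_X$ satisfies the theorem. Since the statement concerns all orderings at $p$, we may renumber so that $e_0<e_1$. Then $\ell(\vec e\,')\leq m-4$ and $|\vec e\,'|=\deg E_{X,\tau}$, so $\vec e\,'$ occurs for $\rho_X$. Proposition~\ref{prop:regen} shows that $\vec e$ occurs for $\rho$, at infinitely many points.

For Theorem~\ref{intro:A}, the map $H^1(\End(E^\bullet))\to H^1(\End E)$ is surjective, so the family of bundles without flags is also versal. This gives the smoothness, the dimension, the closure relations, and the emptiness when $u(\vec e)>m-3$. If $u(\vec e)\leq m-3$, arrange $\vec e$ in decreasing order. Then $\ell(\vec e)=u(\vec e)$, and the type occurs by what we have just proved.
\end{proof}

\begin{cor}\label{cor:theta}
For almost every $\rho$ and all logarithms with $\deg E_\tau=0$, the Malgrange divisor $\Theta$ is nonempty exactly when $m\geq4$. It is singular exactly when $n=2$ and $m\geq6$, or $n\geq3$ and $m\geq7$.
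\end{cor}

\begin{proof}
Put $k=h^0(E_\tau(-1))$. Near $\tau$, the divisor $\Theta$ is cut out by the determinant of a $k\times k$ matrix that vanishes at $\tau$. If $k=1$, then the splitting type is $(1,0,\dots,0,-1)$, we have $u=1$, and the determinant has nonzero differential by versality.

Let $k\geq2$. If $\vec e$ has at least two positive and two negative entries, then $u\geq4$. Otherwise it has an entry equal to $\pm k$, and $u\geq nk-(n-1)\geq n+1$. So the least value of $u$ is $3$ for $n=2$ and $4$ for $n\geq3$, attained by $(2,-2)$, $(2,-1,-1)$ and $(1,1,0,\dots,0,-1,-1)$. In particular, the points with $k=1$ are dense in $\Theta$, and the determinant is a reduced equation. Hence $\Theta$ is singular exactly where $k\geq2$, and we conclude by Theorem~\ref{intro:A}.
\end{proof}

\section{Subbundles on closed surfaces}\label{sec:closed}

In this section we prove Theorem~\ref{intro:B}. The necessity of the inequality is a dimension count. For existence we cut $\Sigma_g$ into pairs of pants and use a wall at each of the $3g-3$ curves. Throughout, we put
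\[
c=n-r,\qquad \delta=nd+rc(g-1).
\]
We use the fact that $\Hom(\pi_1(\Sigma_g),\GL_n(\C))$ is irreducible of dimension $(2g-1)n^2+1$ for $g\geq 2$, see \cite{RBC}. The irreducible representations form a smooth dense open subset $\Rep_g$.

\subsection{The upper bound}
The count of bundles with an endomorphism in the following proof is standard, compare \cite{Sch}.

\begin{prop}\label{prop:upper}
If $\delta>3g-3$, then for almost every $\rho$ no $E_\tau$ has a subbundle of rank $r$ and degree $d$.
\end{prop}

\begin{proof}
If $n=2$ and $\rho$ is irreducible, then the second fundamental form $F\to(E/F)\otimes K$ of a line subbundle is nonzero. So $d\leq g-1$, that is, $\delta\leq3g-3$. Assume now that $n\geq3$.

The pairs $(\rho,\tau)$ admitting a subbundle of rank $r$ and degree at least $d$ form a closed analytic subset of $\Rep_g\times\T_g$. It suffices to show that its fiber over each $\tau$ has codimension greater than $3g-3$. Fix the curve, and let $\mathcal Z$ be a locally closed substack of bundles on which $k=h^0(\End E)$ is constant. The holomorphic connections on $E$, if there are any, form an affine space of dimension $k+n^2(g-1)$. A frame at the base point adds $n^2$ parameters. So the representations with $E\in\mathcal Z$ have codimension at least
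\begin{equation}\label{eq:codim}
n^2(g-1)+1-(\dim\mathcal Z+k).
\end{equation}

\underline{Case 1:} $k=1$. The stack of pairs $F\subset E$ with $\deg F=d$ has dimension $n^2(g-1)+\chi(\Hom(F,E/F))=n^2(g-1)-\delta$, and the dimension is smaller for larger degrees. So \eqref{eq:codim} is at least $\delta$.

\underline{Case 2:} $k>1$. Then $\dim\mathcal Z+k$ is the dimension of the stack of pairs $(E,\phi)$ with $E\in\mathcal Z$ and $\phi$ a nonscalar endomorphism. First let $\phi$ be nilpotent. Filter $E$ by the kernels of its powers, with graded pieces of ranks $n_i$. Let $\mathfrak p$ and $\mathfrak n$ be the sheaves of endomorphisms that preserve and that strictly lower this filtration. The deformations of the filtered bundle together with $\phi\in H^0(\mathfrak n)$ are governed by the complex $\operatorname{ad}\phi\colon\mathfrak p\to\mathfrak n$. This map is generically surjective, because at the generic point the centralizer of $\phi$ has dimension $\sum n_i^2=\operatorname{rk}\mathfrak p-\operatorname{rk}\mathfrak n$. So there are no obstructions, and the stack has dimension $\chi(\mathfrak n)-\chi(\mathfrak p)=(g-1)\sum n_i^2$.

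In general, suppose that $\phi$ has $j$ eigenvalues, and apply this count to each generalized eigenbundle. We obtain ranks $n_1,\dots,n_l$ with sum $n$ and $l\geq\max\{2,j\}$, and the dimension is at most $(g-1)\sum n_i^2+j$. Since $n^2-\sum n_i^2\geq2n-2+2(l-2)$, the number \eqref{eq:codim} is at least $(2n-2)(g-1)-1$, with equality only if $l=j=2$. This gives codimension greater than $3g-3$, except possibly when $n=3$, $g=2$ and $l=j=2$.

In this remaining case $E$ is a direct sum of bundles of ranks one and two. Both inherit a holomorphic connection, so both have degree zero. The hypothesis $\delta>3$ gives $d\geq1$, so the summand of rank two is unstable. This is a proper closed condition, which raises the codimension to at least $4$.
\end{proof}

\subsection{Limit subbundles}
Let $E$ be a bundle on $\PP^1$ with flags at $0$, $1$ and $\infty$, and let $F\subset E$ be a subbundle of rank $r$. The \emph{pattern} of $F$ at a puncture is the set of orders of its local meromorphic sections. It is a union of $r$ residue classes modulo $n$, and it records the Schubert cell containing the fiber of $F$. Let $T_F\subset\Hom(F,E/F)$ be the sheaf of homomorphisms that send $F\cap E^j$ into the image of $E^j$, for all $j$ and at each puncture. Equivalently, their values at the punctures are tangent to these Schubert cells. The deformations of $F$ with fixed patterns have tangent space $H^0(T_F)$ and obstructions in $H^1(T_F)$.

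\begin{lemma}\label{lem:general}
For almost every local system on $\PP^1\setminus\{0,1,\infty\}$ and all orderings, the flagged bundle $E$ has the following properties.
\begin{enumerate}
\item Every subbundle $F\subset E$ satisfies $H^1(T_F)=0$.
\item Suppose that some flagged bundle $E'$, of the same rank and degree as $E$, has a subbundle $F'$ with $H^1(T_{F'})=0$. Then $E$ has a subbundle with the same rank, degree and patterns as $F'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Renumbering a flag affects neither statement, so we may assume that the degree is zero. By Corollary~\ref{cor:pants}, the bundle $E$ is then trivial, and is described by three complete flags in $\C^n$.

Both properties hold for triples of flags outside a countable union of proper subvarieties. Indeed, subbundles are maps from $\PP^1$ to a Grassmannian, and they satisfy $H^1(\Hom(F,E/F))=0$. So (1) says that evaluation at the three punctures is transverse to every product of Schubert cells. For maps of each degree, this holds for general flags by Kleiman's transversality theorem \cite{Kle}. In (2), the subbundle $F'$ extends with its patterns over every small deformation of $E'$. Since $E'$ deforms to the trivial bundle, the constructible set of triples carrying such a subbundle has an interior point. It therefore contains a dense Zariski open set.

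It remains to see that our flags avoid these subvarieties. The connection is a Fuchsian system with residues $A_0+A_1+A_\infty=0$, and the flags are spanned by eigenvectors of the residues. For almost every $(A_0,A_1)$, all such flags for $A_0$ are opposite to all such flags for $A_1$. If the first two flags are opposite, then their Borel subalgebras span $\mathfrak{gl}_n$. So over this open set of triples, the residues preserving the flags form a vector bundle. Hence the pairs $(A_0,A_1)$ with a bad triple of flags form a null set. Its image under the holomorphic monodromy map $\mathfrak{gl}_n^2\to\GL_n(\C)^2$ is also null.
\end{proof}

\begin{setup}\label{setup:closed}
Decompose $\Sigma_g$ into pairs of pants $P_1,\dots,P_{2g-2}$ whose dual graph has the following oriented edges:
\begin{itemize}
\item a \emph{ring edge} from $P_{j-1}$ to $P_j$ for $1\leq j\leq2g-2$, where $P_0=P_{2g-2}$;
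\item a \emph{chord} from $P_j$ to $P_{j+g-1}$ for $1\leq j\leq g-1$.
\end{itemize}
Each edge has a tail and a head as in Setup~\ref{setup:plumb}. We identify $P_j$ with $\PP^1\setminus\{0,1,\infty\}$, with the outgoing ring edge at $0$, the chord at $1$, and the incoming ring edge at $\infty$.

We assume that $\rho$ has skew monodromy along every edge and satisfies Lemma~\ref{lem:general} on every $P_j$. This holds for almost every $\rho$. Indeed, $P_j$ has three distinct boundary curves and connected complement, so $\Sigma_g$ retracts onto it. Restriction from the irreducible variety of representations to $\GL_n(\C)^2$ is therefore surjective, and hence generically a submersion.
\end{setup}

Suppose that an edge is given a wall $\lambda$ and a set $I\subset\Z$, which is a union of $r$ residue classes modulo $n$ with $0\in I$ and $1\notin I$. We extend the bundle by the frame $s_0,\dots,s_{n-1}$ at the tail and by $s'_0,\dots,s'_{n-1}$ at the head. At the tail we use the flag of $\lambda$. At the head we use the ordering that lists the $s'_a$ by decreasing $a$, except that $s'_{kn}$ comes just before $s'_{kn+1}$ for every $k$.

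A \emph{box} is a pair $(a,b)$ with $a\in I$ and $b\notin I$, taken modulo translation by $(n,n)$. Consider the sets of boxes
\[
B^+=\{(a,b)\mid b>a\},\qquad B^-=\{(a,b)\mid b<a\}\cup\{(0,1)\}.
\]
A subbundle has \emph{leading terms $I$} at the tail, or at the head, if it is generated there by sections
\begin{equation}\label{eq:chart}
\varphi_a=s_a+\sum_{b\notin I}h_{ab}s_b,\qquad\text{respectively}\qquad\varphi'_a=s'_a+\sum_{b\notin I}h'_{ab}s'_b\qquad(a\in I),
\end{equation}
where the constants $h_{ab}$ are supported on $B^+$ and the constants $h'_{ab}$ on $B^-$. This is the reduced echelon form of a subbundle whose pattern consists of the orders of the $s_a$, or of the $s'_a$, with $a\in I$. The sections with $0\leq a<n$ form a frame of the subbundle at the puncture.

\begin{defn}
A \emph{limit subbundle} consists of a wall and a set $I$ for each edge, and a subbundle $F_j$ of the resulting bundle $E_j$ for each $P_j$, with leading terms $I$ at both ends of every edge. Its \emph{degree} is $\sum_j\deg F_j$.
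\end{defn}

The sets $B^+$ and $B^-$ cover all boxes and overlap in one. This overlap is the source of the extra $3g-3$ in Theorem~\ref{intro:B}.

\subsection{Regeneration}

\begin{theorem}[Regeneration]\label{thm:regen}
In Setup~\ref{setup:closed}, suppose that there is a limit subbundle of rank $r$ and degree $d$. Then some $E_\tau$ has a subbundle of rank $r$ and degree $d$.
\end{theorem}

\begin{proof}
We first arrange that $h_{01}\neq0$ and $h'_{01}\neq0$ at every edge. By Lemma~\ref{lem:general}(1), the deformations of $F_j$ with fixed patterns form a manifold with tangent space $H^0(T_{F_j})$. Suppose that the coefficient of the box $(0,1)$ vanishes at some puncture, and exchange the positions of the indices $0$ and $1$ in the ordering there. This replaces $T_{F_j}$ by its subsheaf of colength one in which this box is forbidden. The subsheaf has no $H^1$, by Lemma~\ref{lem:general}(1) for the new ordering. So the coefficient has nonzero differential, and a general small deformation of $F_j$ makes it nonzero at all three punctures.

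Rescale the local coordinates so that the closed unit discs are disjoint and the series \eqref{eq:chart} converge on slightly larger punctured discs. Let $P_j^\circ$ be the complement in $P_j$ of the open unit discs. On a neighborhood of $P_j^\circ$, the subbundle $F_j$ has a holomorphic complement, so nearby subbundles are graphs of sections of $\Hom(F_j,E_j/F_j)$. Let $\mathcal B_j$ be the Banach space of such sections that are continuous on $P_j^\circ$, holomorphic in its interior, and have absolutely convergent Fourier series on its boundary. On each boundary circle, the graph of a small element of $\mathcal B_j$ has the form \eqref{eq:chart}, where now all boxes may occur. The coefficients lie in $\ell^1$. They depend holomorphically on the element of $\mathcal B_j$, since they are obtained by a matrix fractional linear transformation over the Banach algebra of absolutely convergent Fourier series.

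Now plumb each edge with its own parameter $L$, so that the $P_j^\circ$ are joined by annuli $|e^L|\leq|z|\leq1$. For each edge consider the equations
\begin{equation}\label{eq:match}
h'_{ab}=x_{a+1}\cdots x_b\,h_{ab}\quad(b>a),\qquad h_{ab}=x_{b+1}\cdots x_a\,h'_{ab}\quad(b<a).
\end{equation}
For $x=x(L)$, they say by \eqref{eq:neck} that $\varphi_a=e^{\lambda_aL}\varphi'_a$ as Laurent series. These series then converge absolutely on both boundary circles of the annulus, and hence on the whole annulus. By Morera's theorem, a solution therefore defines a holomorphic subbundle on the plumbed surface.

We again treat the $x_a$ as independent variables. Near a point $(\xi,0,\dots,0)$, the products in \eqref{eq:match} are uniformly bounded, and define operators on $\ell^1$ that depend holomorphically on $x$. At such a point the only nonzero product is the one for the box $(0,1)$, since $(1,0)$ is not a box. The equations become
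\begin{equation}\label{eq:match0}
h_{ab}=0\ \text{ outside }B^+,\qquad h'_{ab}=0\ \text{ outside }B^-,\qquad h'_{01}=\xi h_{01}.
\end{equation}
The limit subbundle solves them, with $\xi=\xi_0:=h'_{01}/h_{01}\in\C^*$ at each edge.

\begin{claim}
At this solution, the derivative of \eqref{eq:match0} with respect to the $\mathcal B_j$ and the parameters $\xi$ is surjective, with finite dimensional kernel.
\end{claim}

\begin{proof}\renewcommand{\qedsymbol}{$\lozenge$}
The first two groups of equations separate over the pairs of pants. On $\mathcal B_j$, their derivative sends a section to its polar parts, relative to $T_{F_j}$, on the three circles. The kernel is $H^0(T_{F_j})$. Prescribed polar parts in $\ell^1$ extend holomorphically to collars $1<|z|<1+\epsilon$, and define a \v Cech cocycle for $T_{F_j}$. Since $H^1(T_{F_j})=0$, there is a section on the interior of $P_j^\circ$ that differs from them by sections of $T_{F_j}$ on the discs $|z|<1+\epsilon$. It lies in $\mathcal B_j$ and has the prescribed polar parts. The last equation at each edge is solved by varying $\xi$, because $h_{01}\neq0$.
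\end{proof}

At each edge take $L_N$ as in Lemma~\ref{lem:wall}(2), with $\xi=\xi_0$, and substitute $x=x(L_N+\zeta)$ in \eqref{eq:match}. We obtain holomorphic maps of Banach spaces. Near our solution they converge uniformly, and hence with their derivatives, to the map defined by \eqref{eq:match0} with $\xi=\xi_0e^{(\lambda_1-\lambda_0)\zeta}$. By the claim and the implicit function theorem, for large $N$ the equations \eqref{eq:match} have a solution close to the limit subbundle.

It remains to compute the degree. On each annulus, the resulting subbundle has the frame $\varphi_a$ with $a\in I$ and $0\leq a<n$, which agrees with the frame $\varphi'_a$ up to constants. Its degree is thus the sum of its degrees over the $P_j^\circ$ relative to these boundary frames. These integers do not change under a small perturbation. For the limit subbundle they equal $\deg F_j$, since the frames extend over the discs.
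\end{proof}

\subsection{Existence of limit subbundles}
By Lemma~\ref{lem:general}(2), it is enough to exhibit one unobstructed example on each pair of pants. We use direct sums $F\oplus Q$, where $Q$ has rank $c$, and describe their flags by lattice paths.

A \emph{shape} is a nonempty proper subset $\Lambda\subset\Z^2$ that is invariant under translation by $(r,c)$, and that contains $(\alpha-1,\beta)$ and $(\alpha,\beta+1)$ whenever it contains $(\alpha,\beta)$. A \emph{cell} is an element of $\Z^2/\Z(r,c)$.

At a tail, extend local meromorphic frames of $F$ and $Q$ to sequences with $f_{\alpha+r}=zf_\alpha$ and $q_{\beta+c}=zq_\beta$. At a head, do the same with $w^{-1}$ in place of $z$. A shape $\Lambda$ merges the two sequences into one, in which $f_\alpha$ precedes $q_\beta$ exactly when $(\alpha,\beta)\in\Lambda$.

Suppose that an edge is labelled by shapes $\Lambda^-\subset\Lambda^+$ that differ in one cell, represented by $(\alpha_*,\beta_*)$. In the sequence merged by $\Lambda^+$, the section $f_{\alpha_*}$ immediately precedes $q_{\beta_*}$. Number the sequence so that they have indices $0$ and $1$, and let $I$ be the set of indices of the $f_\alpha$. We let the merged sequences play the roles of $s_a$ and $s'_a$, which defines extensions and flags at both ends. Then $F$ has leading terms $I$, and $T_F$ is spanned by the monomial homomorphisms $f_\alpha\mapsto q_\beta$ with
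\begin{equation}\label{eq:cells}
(\alpha,\beta)\in\Lambda^+\ \text{ at the tail},\qquad(\alpha,\beta)\notin\Lambda^-\ \text{ at the head}.
\end{equation}
At both ends, $F$ is extended by the frame $f_{\alpha_*},\dots,f_{\alpha_*+r-1}$. Replacing $\alpha_*$ by $0$ changes the degrees on the two sides by opposite amounts, and the same holds for $Q$. So the total degrees over all the pairs of pants may be computed with the frames $f_0,\dots,f_{r-1}$ and $q_0,\dots,q_{c-1}$.

\begin{prop}\label{prop:limit}
In Setup~\ref{setup:closed}, if $\delta\leq3g-3$, then there is a limit subbundle of rank $r$ and degree $d$.
\end{prop}

\begin{proof}
We choose the shapes, then the frames, and finally the walls.

For $k\in\Z$, put $\Lambda(k)=\{(\alpha,\beta)\mid r\beta-c\alpha\geq k\}$. Remove the cells of $\Lambda(0)$ one at a time, in nondecreasing order of $r\beta-c\alpha$. This gives shapes
\[
\Lambda(0)=\Lambda_0\supset\Lambda_1\supset\Lambda_2\supset\cdots.
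\]
Each multiple of $\gcd(r,c)$ is the value of $r\beta-c\alpha$ on exactly $\gcd(r,c)$ cells, and $\delta$ is such a multiple. So $\Lambda(\delta)=\Lambda_\delta$ if $\delta\geq0$, and $\Lambda(\delta)\supset\Lambda_0$ otherwise. In both cases the hypothesis gives
\begin{equation}\label{eq:close}
\Lambda(\delta)\supseteq\Lambda_{3g-3}.
\end{equation}

Put $k_1=0$. Let $k_{j+1}=k_j+2$ for $1\leq j\leq g-1$, and $k_{j+1}=k_j+1$ for $g\leq j\leq2g-2$. Then $k_{2g-1}=3g-3$. Label the ring edge entering $P_j$ by $\Lambda^+=\Lambda_{k_j}$ and $\Lambda^-=\Lambda_{k_j+1}$. Label every chord by
\[
\Lambda^-=\{(\alpha,\beta)\mid\lfloor\beta/c\rfloor\geq\lfloor\alpha/r\rfloor\},\qquad\Lambda^+=\Lambda^-\cup\{\text{the cell of }(0,-1)\}.
\]

On each $P_j$, with global coordinate $z$, let $F$ and $Q$ be trivial. Extend constant frames $f_0,\dots,f_{r-1}$ and $q_0,\dots,q_{c-1}$ by $f_{\alpha+r}=zf_\alpha$ and $q_{\beta+c}=zq_\beta$. We use these sequences at both $0$ and $\infty$, with one exception. At the puncture $0$ of $P_{2g-2}$ we use the shifted sequences $f_{\alpha+\alpha_0}$ and $q_{\beta+\beta_0}$, where
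\[
\alpha_0=-d,\qquad\beta_0=d+c(g-1),\qquad\text{so that}\quad r\beta_0-c\alpha_0=\delta.
\]
At the tail of a chord we start from general constant frames of $F$ and $Q$. At the head of a chord we start from a constant frame of $F$, and a constant frame of $Q$ divided by $z-1$. The total degree of $F$ is then $-\alpha_0=d$, and that of $Q$ is $-\beta_0+c(g-1)=-d$.

\begin{claim}
On every $P_j$ we have $H^1(T_F)=0$.
\end{claim}

\begin{proof}\renewcommand{\qedsymbol}{$\lozenge$}
View the sections of $T_F$ as matrices of functions of $z$. By \eqref{eq:cells}, at the head of a chord they are the regular matrices. At the tail of a chord they may also have a simple pole, with residue a multiple of one general matrix of rank one. Let $T'\subset T_F$ be the subsheaf of matrices regular at $1$.

The monomial matrices are indexed by cells. Such a monomial is a section of $T'$ near $\infty$ when its cell lies outside $\Lambda_{k_j+1}$. For $j<2g-2$, it is a section near $0$ when its cell lies in $\Lambda_{k_{j+1}}$. For $j=2g-2$, it is a section near $0$ when its cell lies in $\Lambda_0+(\alpha_0,\beta_0)=\Lambda(\delta)$, which contains $\Lambda_{k_{j+1}}$ by \eqref{eq:close}. The monomials that fail both conditions form a basis of $H^1(T')$.

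If $j\geq g$, there are none. If $j\leq g-1$, there is exactly one, and $T'\cong\OO(-2)\oplus\OO(-1)^{\oplus(rc-1)}$, where the summands are the matrix entries. In this case $P_j$ carries the tail of a chord. A general matrix of rank one has a nonzero entry in the summand $\OO(-2)$, so allowing the pole at $1$ kills $H^1$.
\end{proof}

Finally, choose any wall at each edge. The degree of $E_j$ is the sum of the traces over the edges entering $P_j$, minus the sum over the edges leaving it. These degrees add up to zero, as do the degrees of our bundles $F\oplus Q$. By Lemma~\ref{lem:wall}(1) we may change each trace by an arbitrary integer. Since the dual graph is connected, we can choose the walls so that $\deg E_j=\deg(F\oplus Q)$ on every $P_j$. Lemma~\ref{lem:general}(2) now gives subbundles $F_j\subset E_j$ with the required leading terms and with total degree $d$.
\end{proof}

Combining Proposition~\ref{prop:upper}, Theorem~\ref{thm:regen} and Proposition~\ref{prop:limit}, we obtain Theorem~\ref{intro:B}.

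\begin{theorem}\label{thm:closed}
Let $g\geq2$. For almost every $\rho\colon\pi_1(\Sigma_g)\to\GL_n(\C)$, all $0<r<n$ and all $d\in\Z$, some $E_\tau$ has a subbundle of rank $r$ and degree $d$ if and only if $nd+r(n-r)(g-1)\leq3g-3$.
\end{theorem}

The cases with $d\geq0$ decide when stability can fail somewhere in the family.

\begin{cor}
Let $g\geq2$. For almost every $\rho$, the following hold.
\begin{enumerate}
\item If $n=3$, then some $E_\tau$ fails to be semistable if and only if $g\geq4$.
\item If $n=4$, then every $E_\tau$ is semistable, and some $E_\tau$ is not stable.
\item If $n\geq5$, then every $E_\tau$ is stable.
\end{enumerate}
\end{cor}

\begin{thebibliography}{GKM00}

\bibitem[AB94]{AB} D.~V. Anosov and A.~A. Bolibruch, \emph{The Riemann--Hilbert problem}, Aspects of Mathematics E22, Vieweg, 1994.

\bibitem[Agg26]{Agg} D.~Aggarwal, \emph{Brill--Noether theory for totally ramified covers of the projective line}, arXiv:2604.26193.

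\bibitem[BH26]{BH} A.~Bud and R.~Haburcak, \emph{Pointed Hurwitz--Brill--Noether theory}, arXiv:2610.38023.

\bibitem[BHH16]{BHH} I.~Biswas, V.~Heu and J.~Hurtubise, \emph{Isomonodromic deformations of logarithmic connections and stability}, Math. Ann. \textbf{366} (2016), 121--140.

\bibitem[FG21]{FG} G.~Faraco and S.~Gupta, \emph{Monodromy of Schwarzian equations with regular singularities}, arXiv:2109.04044.

\bibitem[GKM00]{GKM} D.~Gallo, M.~Kapovich and A.~Marden, \emph{The monodromy groups of Schwarzian equations on closed Riemann surfaces}, Ann. of Math. \textbf{151} (2000), 625--704.

\bibitem[Gup19]{Gup} S.~Gupta, \emph{Monodromy groups of $\mathbb{C}\mathrm{P}^1$-structures on punctured surfaces}, arXiv:1909.10771.

\bibitem[Guz12]{Guz} D.~Guzzetti, \emph{Pole distribution of PVI transcendents close to a critical point}, Phys. D \textbf{241} (2012).

\bibitem[Heu09]{Heu} V.~Heu, \emph{Stability of rank 2 vector bundles along isomonodromic deformations}, Math. Ann. \textbf{344} (2009), 463--490.

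\bibitem[Jim82]{Jim} M.~Jimbo, \emph{Monodromy problem and the boundary condition for some Painlev\'e equations}, Publ. Res. Inst. Math. Sci. \textbf{18} (1982), 1137--1161.

\bibitem[Kle74]{Kle} S.~L. Kleiman, \emph{The transversality of a general translate}, Compositio Math. \textbf{28} (1974), 287--297.

\bibitem[LL24]{LL} A.~Landesman and D.~Litt, \emph{Geometric local systems on very general curves and isomonodromy}, J. Amer. Math. Soc. \textbf{37} (2024), 683--729.

\bibitem[LLV25]{LLV} E.~Larson, H.~Larson and I.~Vogt, \emph{Global Brill--Noether theory over the Hurwitz space}, Geom. Topol. \textbf{29} (2025), 193--257.

\bibitem[Mal83]{Mal} B.~Malgrange, \emph{Sur les d\'eformations isomonodromiques. I. Singularit\'es r\'eguli\`eres}, Mathematics and physics (Paris, 1979/1982), Progr. Math. 37, Birkh\"auser, 1983, 401--426.

\bibitem[Nas21]{Nas} G.~Nascimento, \emph{Monodromies of projective structures on surface of finite-type}, arXiv:2105.07084.

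\bibitem[Pfl26]{Pfl} N.~Pflueger, \emph{Transmission permutations and Demazure products in Hurwitz--Brill--Noether theory}, arXiv:2604.03895.

\bibitem[RBC96]{RBC} A.~S. Rapinchuk, V.~V. Benyash-Krivetz and V.~I. Chernousov, \emph{Representation varieties of the fundamental groups of compact orientable surfaces}, Israel J. Math. \textbf{93} (1996), 29--71.

\bibitem[RT99]{RT} B.~Russo and M.~Teixidor i Bigas, \emph{On a conjecture of Lange}, J. Algebraic Geom. \textbf{8} (1999), 483--496.

\bibitem[Sch16]{Sch} O.~Schiffmann, \emph{Indecomposable vector bundles and stable Higgs bundles over smooth projective curves}, Ann. of Math. \textbf{183} (2016), 297--362.

\end{thebibliography}

\end{document}
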